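\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\CL}{\mbox{\bf CL8}}
\newcommand{\CLS}{\mbox{\bf CL8S}}
\newcommand{\KS}{\mbox{\bf KS}}
\newcommand{\KSc}{\mbox{\bf KS}^{\mathrm c}}
\newcommand{\LK}{\mbox{\bf LK}}
\newcommand{\MLK}{\mbox{\bf MLK}}
\newcommand{\der}{\Rightarrow}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definitionn}[theorem]{Definition}
\newtheorem{conventionn}[theorem]{Convention}
\newenvironment{definition}{\begin{definitionn}\em}{\end{definitionn}}
\newenvironment{convention}{\begin{conventionn}\em}{\end{conventionn}}
\newenvironment{proof}{\noindent{\bf Proof.} }{\ $\Box$\medskip}

\title{Cut, sharing and copying in cirquent calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

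\begin{document}
\maketitle

\begin{abstract}
Japaridze gave polynomial size proofs of the pigeonhole principle in the cut-free cirquent calculus \CL, and asked whether cut can be eliminated there without exponential growth. We show that it can be eliminated in polynomial time, for all cirquents, and that on circuits \CL\ is polynomially equivalent to extended Frege. The same holds, with Frege in place of extended Frege, when size is measured after all sharing has been undone. The argument also gives polynomial cut elimination for the calculus of structures with cocontraction, and a polynomial simulation of sequent calculus by its tree-like monotone fragment on monotone sequents. In both cases the best previous bound was quasipolynomial. Finally, we show that cocontraction cannot be dropped: we prove an exponential lower bound for the cut-free system \KS, on tautologies that have short Frege proofs.
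\end{abstract}

\section{Introduction}

A proof that is denied the cut rule has to find its economies elsewhere. Deep inference offers two: a part of a formula may be {\em shared} between several places, or it may be {\em copied}. This paper is about the following question.
\begin{center}
{\em If a proof may share or copy, does it still need cut in order to be short?}
\end{center}

In \cite{Jap08}, Japaridze introduced the cirquent calculus \CL, whose lines are circuit-like objects, together with a symmetric extension \CLS\ that contains cut. He showed that \CL\ p-simulates cut-free sequent calculus and has polynomial size proofs of the pigeonhole principle. He left open whether cut can be eliminated without an exponential cost. He also contrasted \CL\ with the cut-free calculus of structures, in which short proofs of that principle were conjectured not to exist.

The calculus of structures has two standard cut-free versions. One is the minimal system \KS\ \cite{BT01}. The other, which we call $\KSc$, adds the copying rule $x\to x\wedge x$, known as cocontraction. We prove three things.

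\begin{enumerate}
\item \CL\ p-simulates \CLS\ on all cirquents, and on circuits it is p-equivalent to extended Frege. If size is measured after undoing all sharing, the same is true with Frege in place of extended Frege (Theorem \ref{cl8}).
\item $\KSc$ is p-equivalent to Frege. The tree-like monotone sequent calculus \MLK\ p-simulates the full sequent calculus \LK\ on monotone sequents (Theorem \ref{ksc}).
\item There are tautologies $H_n$ of length $O(n^3)$ with polynomial size Frege proofs, all of whose \KS-proofs have size $2^{\Omega(n^{1/3})}$ (Theorem \ref{lower}).
\end{enumerate}

So the pigeonhole principle is not special: whatever is easy for extended Frege is easy for \CL. Moreover, by \cite{Buss87}, that principle has \CL-proofs which remain polynomial when written out as formulas. And \CL\ does have an exponential speedup over \KS.

The closest earlier work is that of Atserias, Galesi and Pudl\'ak \cite{AGP02}. They removed negation from Frege proofs by means of threshold formulas, using the pseudocomplements of Berkowitz \cite{Ber82}, at a quasipolynomial cost. Je\v r\'abek \cite{Jer09} transferred this to $\KSc$, and a direct proof is in \cite{BGGP16}. Later, Je\v r\'abek \cite{Jer11} and Buss, Kabanets, Kolokolova and Kouck\'y \cite{BKKK20} formalized the sorting network of \cite{AKS83}, which made the simulation by {\em dag-like} \MLK\ polynomial. That simulation reuses lemmas in an essential way, and it did not settle the tree-like case or the case of $\KSc$. Das and Delkos \cite{DD25} adapted the method to branching programs. Kraj\'\i\v cek \cite{Kra26} describes extended Frege by rewriting of circuits, but with the complement laws, and hence cut, available. Cut-free systems with extension are studied in \cite{Str12}.

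Results 2 and 3 confirm the two conjectures recorded in the introduction of \cite{Das15}, namely that $\KSc$ p-simulates Frege and that \KS\ does not p-simulate $\KSc$. As far as we know, no superpolynomial lower bound for \KS\ was known before. We do not settle whether the pigeonhole principle itself has polynomial size \KS-proofs. It has quasipolynomial ones \cite{Das14}.

Section \ref{s2} fixes the systems and two measures of size. Section \ref{s3} recasts the method of \cite{AGP02} in the form we need. Section \ref{s4} contains the first new ingredient, a recursion from $n$ variables to about $n^{2/3}$ variables that makes the reuse of lemmas affordable. Section \ref{s5} applies it to \CL. Section \ref{s6} proves the lower bound, using the second new ingredient: a reading of formulas as electrical networks whose resistances are noncommuting matrices. Its proof is independent of Sections \ref{s3}--\ref{s5}.

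\section{Cirquents, formulas and their sizes}\label{s2}

A {\bf cirquent} is a rooted directed acyclic graph whose nodes are {\bf ports}, which are childless and labeled with literals, and {\bf gates}, which are conjunctive or disjunctive. It is a {\bf circuit} if no two ports have the same label. An {\bf instance} of a cirquent is obtained by renaming atoms, not necessarily injectively.

A \CL-proof is a sequence of cirquents that starts with a single childless conjunctive gate and proceeds by the following rules \cite[Section 3]{Jap08}. The first three, together with their reversals, are the {\bf restructuring} rules.
\begin{itemize}
\item {\bf Flattening} deletes a gate whose only parent has the same type, and hands its children to that parent. Its reversal is {\bf deepening}.
\item {\bf Globalization} merges two gates with the same type and the same children.
\item {\bf Shortening} deletes a gate with exactly one child, and connects that child to its parents. Its reversal is {\bf lengthening}.
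\item {\bf Coupling} turns a childless conjunctive gate into a disjunctive gate whose children are two new ports with opposite labels.
\item {\bf Weakening} gives a disjunctive gate additional children, old or new.
\item {\bf Pulldown} passes some children of a disjunctive gate $a$ to a disjunctive gate $c$, provided that the only parent of $a$ is a conjunctive gate whose only parent is $c$.
\end{itemize}
\CLS\ also has the duals of the last three rules, obtained by interchanging premise with conclusion and conjunction with disjunction. The dual of coupling is {\bf cut}. It deletes two opposite ports.

{\bf Formulas} are built from literals, $\top$ and $\bot$ by binary $\wedge$ and $\vee$. Only in Frege proofs do we allow negation of compound formulas. A formula is {\bf monotone} if it has no negated atoms. A cirquent $C$ determines a formula $F_C$: break up the gates with many children into binary ones, omit unary gates, and undo all sharing. By a Frege proof of a circuit $C$ we mean one of $F_C$.

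A \KS-proof is a sequence of formulas that starts with $\top$ and proceeds by rewriting subformulas. The rules are
\[
\begin{array}{ll}
\mbox{\bf identity: } \top\to x\vee\neg x, & \mbox{\bf switch: } A\wedge(B\vee C)\to(A\wedge B)\vee C,\\
\mbox{\bf weakening: } \bot\to x, & \mbox{\bf medial: } (A\wedge B)\vee(C\wedge D)\to(A\vee C)\wedge(B\vee D),\\
\mbox{\bf contraction: } x\vee x\to x,
\end{array}
\]
where $x$ is a literal. In addition there are the equations of associativity and commutativity, and $A\wedge\top=A$, $A\vee\bot=A$, $\top\vee\top=\top$, $\bot\wedge\bot=\bot$. The system $\KSc$ adds {\bf cocontraction}, $x\to x\wedge x$. The rule $x\to\top$ is called {\bf coweakening}.

\begin{fact}[\cite{BT01,BG09,Jer09,BGGP16}]\label{known}
Frege p-simulates $\KSc$. Weakening, contraction, cocontraction and coweakening for arbitrary formulas reduce in polynomial time to their versions for literals, using switch and medial. Coweakening can be eliminated in polynomial time from proofs in $\KSc$ extended with it.
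\end{fact}

\begin{convention}
The {\bf unfolded size} of a formula is its number of symbols, and that of a cirquent is the number of paths starting at its root. The {\bf compressed size} of a formula is the number of its distinct subformulas, and that of a cirquent is its number of nodes and edges. The size of a proof is the sum of the sizes of its lines. Unless we say otherwise, formulas are measured by unfolded size. ``One can construct'' means that there is a polynomial time algorithm. ``In either measure'' means that this holds when input and output are both measured by unfolded size, and also when both are stored as graphs and measured by compressed size.
\end{convention}

Compressed size is the ordinary size of a cirquent. Frege with compressed size is circuit Frege, which is p-equivalent to extended Frege \cite{CR79,Jer04}. This is the sense in which we speak of extended Frege proofs of circuits.

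\section{Positive derivations}\label{s3}

In this section literals are treated as unrelated variables. The {\bf positive rules} are associativity, commutativity, $A\wedge\top=A$ and $A\vee\bot=A$, all in both directions, together with switch and
\[
\bot\to A,\qquad A\vee A\to A,\qquad A\to A\wedge A,\qquad A\to\top .
\]
A {\bf step} passes from $\xi[l]$ to $\xi[r]$, where $l\to r$ is an instance of a rule and $\xi$ is a formula with any number of occurrences of a hole. The size of a step includes that of $\xi$. We write $A\der B$ for a sequence of steps from $A$ to $B$, and call it a {\bf derivation}.

Substituting formulas of size at most $t$ for the variables of a derivation, or placing it in a context of size at most $t$, multiplies its size by at most a polynomial in $t$ and the number of variables substituted. This holds in either measure.

Distributivity follows from cocontraction and two switches, and its dual from two switches and contraction. Passing through normal forms, we see that every implication that is valid for independent variables has a derivation. We use instances of fixed valid implications, and their iterations along long conjunctions and disjunctions, without comment.

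If $\xi$ has one hole, then applying switch or associativity along the path to it gives
\begin{equation}\label{push}
B\wedge\xi[A]\der\xi[B\wedge A],\qquad \xi[A\vee B]\der\xi[A]\vee B .
\end{equation}
Doing this for each occurrence of a variable $x$ in a formula $T$ gives derivations
\begin{equation}\label{split}
T\der x\vee T[x:=\bot],\qquad x\wedge T[x:=\top]\der T
\end{equation}
of size polynomial in the unfolded size of $T$.

Let $F$ have atoms $x_1,\dots,x_m$. We write $F^+$ for its negation normal form with a new variable $y_i$ in place of each $\neg x_i$, and $F^-$ for $(\neg F)^+$. Put
\[
E(x,y)=\bigwedge_i(x_i\vee y_i),\qquad K(x,y)=\bigvee_i(x_i\wedge y_i).
\]
The next lemma is essentially the ``simple form'' of \cite{BGGP16}.

\begin{lemma}\label{simple}
From a Frege proof of $F$ one can construct $E\der F^+\vee K$, in either measure.
\end{lemma}

\begin{proof}
Replace by $\top$ all atoms of the proof that are not in $F$. Let $G$ range over the distinct subformulas of the proof, and put $E^*=\bigwedge_G(G^+\vee G^-)$ and $K^*=\bigvee_G(G^+\wedge G^-)$. We get $E\der E^*$ by adding the conjuncts one at a time, shorter $G$ first. Each follows from at most two conjuncts already present, by a fixed valid implication. Dually, $K^*\der K$.

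Suppose that $G$ is inferred from $G_1,\dots,G_p$ by a Frege rule. Then $E^*\wedge G_1^+\wedge\dots\wedge G_p^+\der G^+\vee K^*$. Indeed, take two independent variables for each schematic letter of the rule and its negation. If in each pair at least one is true and not both are, then they describe a classical assignment, and the rule is sound for it. So we are again using a fixed valid implication.

Hence, if $F_1,F_2,\dots$ are the lines of the proof, we can pass from $E^*\wedge(K^*\vee(F_1^+\wedge\dots\wedge F_j^+))$ to the same formula with $j+1$ in place of $j$. Start with $j=0$, and at the end discard what is not needed.
\end{proof}

\begin{definition}
A {\bf counter} for $x_1,\dots,x_m$ consists of monotone formulas $T_0,\dots,T_M$ in these variables and derivations
\[
\top\der T_0,\qquad T_M\der\bot,\qquad T_k[x_i:=\bot]\der T_{k+1}[x_i:=\top]\quad(k<M,\ 1\le i\le m).
\]
Its {\bf width} is the total unfolded size of the formulas $T_k$. Its {\bf cost} is the total unfolded size of the derivations.
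\end{definition}

Given a counter, put $N^k_i=T_k[x_i:=\bot]$. By (\ref{split}) and the definition,
\begin{equation}\label{pseudo}
T_k\der E(x,N^k),\qquad K(x,N^k)\der T_{k+1}.
\end{equation}
We will also use {\bf chaining}. Derivations $A\wedge T_k\der B\vee T_{k+1}$, for all $k<M$, yield $A\der B$. Indeed, each of them takes $A\wedge(B\vee T_k)$ to $A\wedge(B\vee T_{k+1})$, and the two remaining derivations of the counter supply the beginning and the end.

\begin{lemma}\label{uncut}
From a Frege proof of $F$ and a counter for its atoms one can construct $E\der F^+$, in either measure.
\end{lemma}

\begin{proof}
In the derivation of Lemma \ref{simple}, substitute $y_i\wedge N_i^k$ for $y_i$. With (\ref{pseudo}) we get
\[
E(x,y)\wedge T_k\der E(x,y\wedge N^k)\der F^+(x,y\wedge N^k)\vee K(x,y\wedge N^k)\der F^+(x,y)\vee T_{k+1}.
\]
Now apply chaining.
\end{proof}

The following variant lets us use classical reasoning about a {\em small number} of large formulas. It is important that the bound is linear in $z$ and $z'$.

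\begin{lemma}\label{local}
Let $A,B,A_l,B_l$ be monotone formulas in $x_1,\dots,x_m$, and let $\sigma$ substitute formulas for these variables. Suppose we are given a Frege proof $\pi$ of
\[
\Bigl(\bigwedge_l(A_l\to B_l)\Bigr)\to(A\to B),
\]
derivations $\sigma A_l\der\sigma B_l$ of total size $z$, and a counter for $m$ variables of width $t$ and cost $z'$. Then one can construct $\sigma A\der\sigma B$ of size at most $p\cdot(1+z+z')$, where $p$ is polynomial in $t$ and the sizes of $\pi$ and $\sigma$.
\end{lemma}

\begin{proof}
For monotone $G$, the formula $G^-$ contains only the $y_i$, and induction on $G$ gives $G\wedge G^-\der K$. Write $\widetilde G$ for $G^-(N^k)$. By (\ref{pseudo}), $G\wedge\widetilde G\der T_{k+1}$. By Lemma \ref{simple} with $N^k$ substituted for $y$, and (\ref{pseudo}) again,
\[
T_k\der\bigvee_l(A_l\wedge\widetilde{B_l})\vee\widetilde A\vee B\vee T_{k+1}.
\]
Apply $\sigma$, conjoin $\sigma A$, and rewrite each $\sigma A_l$ into $\sigma B_l$ by the given derivation. Then rewrite $\sigma(B_l\wedge\widetilde{B_l})$ and $\sigma(A\wedge\widetilde A)$ into $\sigma T_{k+1}$. This gives $\sigma A\wedge\sigma T_k\der\sigma B\vee\sigma T_{k+1}$, and chaining finishes the job.

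Each given derivation, including those of the counter, has been copied polynomially many times, under substitutions and in contexts of polynomial size. None of these polynomials involves $z$ or $z'$.
\end{proof}

\section{Counters of polynomial cost}\label{s4}

We rely on one deep published result.

\begin{fact}[\cite{AKS83,Jer11,BKKK20}]\label{aks}
In time polynomial in $m$ one can construct monotone formulas $S^m_p(x_1,\dots,x_m)$, for $0\le p\le m+1$, and Frege proofs of
\[
S^m_0,\qquad\neg S^m_{m+1},\qquad S^m_p[x_i:=\bot]\to S^m_{p+1}[x_i:=\top]\quad(p\le m).
\]
\end{fact}

By switching the variables one at a time, Frege then proves that $S^m_p$ holds iff at least $p$ of its arguments are true, where the latter is expressed by the counting formulas of \cite{Buss87}. So elementary counting arguments about the $S^m_p$ have Frege proofs constructible in polynomial time.

These proofs contain negation. To remove it we need a counter, which is what we are trying to build. In \cite{AGP02} the circle is broken by going from $n-1$ variables to $n$. Each such stage copies the earlier derivations many times, so the result is exponential unless lemmas can be reused. We go from about $n^{2/3}$ variables to $n$ instead, and then the losses at the successive stages multiply to a polynomial. The formulas that make this possible are modeled on Leighton's columnsort \cite{Lei85}.

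\begin{lemma}\label{counter}
A counter for $n$ variables can be constructed in time polynomial in $n$.
\end{lemma}

\begin{proof}
For bounded $n$, take any threshold formulas and any derivations. A counter for more variables gives one for fewer by substituting $\bot$. So let $n=s^3$ be large, put $r=s^2$, and suppose that we have a counter for $4r+6$ variables. By {\em local reasoning} we mean an application of Lemma \ref{local} with this counter, that is, a classical argument about at most $4r+6$ formulas.

Divide the variables into $s$ {\em blocks} of size $r$. For $1\le j\le s$ and $1\le p\le r$, put $X_{j,p}=S^r_p(\mbox{block }j)$. For $1\le a\le s$, let {\em column} $a$ be the list of the $r$ formulas $X_{j,p}$ with $p\equiv a\pmod s$. Put
\[
Y_{(p-1)s+a}=S^r_p(\mbox{column }a)\qquad(1\le p\le r).
\]
This defines $Y_1,\dots,Y_n$. Let $Y_\ell=\top$ for $\ell\le0$ and $Y_\ell=\bot$ for $\ell>n$. Finally, put
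\[
T_k=S^{2r+1}_{r+1}(Y_{k-r},\dots,Y_{k+r})\qquad(0\le k\le n+1).
\]
The width is polynomial in $n$, and does not depend on the smaller counter. Since $r+1$ arguments of $T_0$ are $\top$ and $r+1$ arguments of $T_{n+1}$ are $\bot$, local reasoning gives $\top\der T_0$ and $T_{n+1}\der\bot$.

\medskip
{\em Step 1: $Y_\ell\der Y_{\ell'}$ whenever $\ell-\ell'\ge r$.} This is trivial unless both indices are in $\{1,\dots,n\}$. Write $\ell=(p-1)s+a$ and $\ell'=(p'-1)s+a'$. Then $p'\le p-s$.

Local reasoning about a block gives $X_{j,h}\der X_{j,h'}$ for $h\ge h'$. Use these as hypotheses in local reasoning about the at most $2r$ entries of columns $a$ and $a'$. If $a\ne a'$, the entries that block $j$ contributes to the two columns alternate in the sequence $X_{j,1},X_{j,2},\dots$. So its numbers of true entries in the two columns differ by at most one. Therefore, if column $a$ has at least $p$ true entries, column $a'$ has at least $p-s\ge p'$.

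\medskip
Now fix $i$ and $k\le n$. Write $G^0$ for $G[x_i:=\bot]$ and $G^1$ for $G[x_i:=\top]$. Weakening gives $G^0\der G^1$. Put $U=T_k^0$ and $V=T_{k+1}^1$. Call $G$ {\bf settled} once we have derived
\[
G^1\wedge U\der G^0\vee V.
\]
Our goal $U\der V$ amounts to settling $x_i$.

\medskip
{\em Step 2: every $Y_\ell$ can be settled.} We reason locally about $Y^0_j$ and $Y^1_j$, for $j=\ell$ and for $k-r\le j\le k+r+1$. These are at most $4r+6$ formulas. The hypotheses are $Y_j^0\der Y_j^1$ and the substitution instances of Step 1. Assume that $U$ is true and $V$ is false. We must show that $Y_\ell^1$ implies $Y_\ell^0$.

Since $U$ is true, some $Y^0_j$ with $k\le j\le k+r$ is true. So if $\ell\le k-r$, then $Y_\ell^0$ is true. Since $V$ is false, some $Y^1_j$ with $k+1-r\le j\le k+1$ is false. So if $\ell>k+r$, then $Y^1_\ell$ is false. In the remaining range $k-r<j\le k+r$, at least $r$ of the $Y^0_j$ and at most $r$ of the $Y^1_j$ are true. As $Y_j^0$ implies $Y_j^1$, the two agree throughout this range.

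\medskip
{\em Step 3: if $S^r_p(G_1,\dots,G_r)$ is settled for $1\le p\le r$, then every $G_j$ can be settled.} We reason locally about the $2r+2$ formulas $G_j^0$, $G_j^1$, $U$ and $V$. If $U$ is true and $V$ is false, the hypotheses say that there are no more true $G^1_j$ than true $G^0_j$. As $G_j^0$ implies $G_j^1$, they agree for every $j$.

Applying Step 3 to the columns settles all $X_{j,p}$. Applying it to the block of $x_i$ then settles $x_i$. So we have a counter.

\medskip
Applications of Lemma \ref{local} have been nested to depth five, and each has polynomially many hypotheses. So the cost $Z(n)$ satisfies
\[
Z(n)\le n^d\cdot Z\bigl(4\lceil n^{1/3}\rceil^2+6\bigr)
\]
for an absolute constant $d$ and all large $n$. The argument on the right is at most $n^{3/4}$ for large $n$, so induction gives $Z(n)=O(n^{4d})$. The algorithm makes a single recursive call and otherwise takes time polynomial in $n$ and in the size of the counter returned.
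\end{proof}

For a formula $F$, let $E_F$ be the conjunction of the formulas $P\vee\neg P$, over all atoms $P$ that occur in $F$ with both signs.

\begin{lemma}\label{positive}
From a Frege proof of a formula $F$ one can construct, in either measure, a derivation $E_F\der F$ that contains only literals of $F$.
\end{lemma}

\begin{proof}
Take $E\der F^+$ from Lemmas \ref{uncut} and \ref{counter}. Substitute $\top$ for every $x_i$ or $y_i$ that does not occur in $F^+$, and $\neg x_i$ for every remaining $y_i$. A conjunct of $E$ that now contains $\top$ can be obtained from $\top$ by weakening.
\end{proof}

\begin{theorem}\label{ksc}
$\KSc$ is p-equivalent to Frege. Tree-like \MLK\ p-simulates \LK\ on monotone sequents.
\end{theorem}

\begin{proof}
In unfolded size, a step with many holes is a short sequence of steps with one hole. The formula $E_F$ is obtained from $\top$ by identities. So the first statement follows from Lemma \ref{positive} and Fact \ref{known}.

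An \LK-proof of a monotone sequent $\Gamma\vdash\Delta$ gives a Frege proof of $\bigwedge\Gamma\to\bigvee\Delta$. Lemma \ref{local}, with no hypotheses and the counter of Lemma \ref{counter}, gives $\bigwedge\Gamma\der\bigvee\Delta$. Each step of this derivation has a tree-like \MLK-proof of polynomial size, by induction on its context. Join these proofs by cuts, using each once.
\end{proof}

\section{\CL\ versus Frege systems}\label{s5}

Two things remain to be done. We have to get from arbitrary cirquents to circuits, and we have to carry out derivations in \CL, which has no coweakening.

\begin{lemma}\label{tofrege}
From a \CLS-proof of a cirquent $C$ one can construct, in either measure, a circuit $C'$ of which $C$ is an instance, and a Frege proof of $C'$. If $C$ is a circuit, we may take $C'=C$.
\end{lemma}

\begin{proof}
Form a graph whose vertices are the ports of the proof, each followed from its creation to its deletion or to the end. Link two ports if they are created by the same coupling or deleted by the same cut. Every port has at most one link of each kind, and linked ports have opposite labels. Give each connected component an atom of its own, keeping the signs of the ports. The result is still a proof, of some $C'$ that has $C$ as an instance.

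A port of $C'$ has no cut link. So if a component contains two ports of $C'$, it is a path with these two as its ends, and its links alternate, beginning and ending with a coupling. The number of links is then odd, so the two ports have opposite signs. Thus $C'$ is a circuit. If $C$ was already a circuit, we skip the renaming.

Now read all ports classically. For consecutive cirquents $D,D'$, Frege proves $F_D\to F_{D'}$ node by node, children first. At the lowest gate involved in the rule, the implication is an elementary law for long conjunctions and disjunctions. At its ancestors it follows by monotonicity. All formulas used are built from formulas of nodes of $D$ and $D'$, so this is polynomial in either measure.
\end{proof}

Call a derivation {\bf strict} if it does not use $A\to\top$, although it may use the extra rule $A\wedge A\to A$.

\begin{lemma}\label{strict}
From a derivation $D\der F$ that contains only literals of $F$ one can construct, in either measure, a strict one with the same property.
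\end{lemma}

\begin{proof}
Let $\Theta=\top\vee L_1\vee\dots\vee L_p$, where the $L_j$ are the literals of $F$. By weakening, $\top$, $\bot$ and each $L_j$ strictly derive $\Theta$.

We use the following device. Suppose that each subformula $H$ of a formula $G$ has been assigned a formula $H^*$. Suppose also that we have strict derivations of $H^*$ from $H$ for the leaves, and of $(H_1\circ H_2)^*$ from $H_1^*\circ H_2^*$ for $\circ\in\{\wedge,\vee\}$. Go through the distinct subformulas of $G$, shorter ones first, and rewrite all occurrences of each simultaneously. This strictly derives $G^*$ from $G$. Between these stages the formula is a part of $G$ with starred formulas attached, so the result is polynomial in either measure.

Taking $H^*=\Theta$ gives $A\der\Theta$ for every $A$ in our literals. Next let $\xi$ be a context, treat its hole as a leaf holding $\Theta$, and take $H^*=H[\top]\wedge\Theta$. This gives $\xi[\Theta]\der\xi[\top]\wedge\Theta$. Here a conjunction is handled by $\Theta\wedge\Theta\to\Theta$. For a disjunction, weaken both disjuncts of $(H_1\wedge\Theta)\vee(H_2\wedge\Theta)$ to $(H_1\vee H_2)\wedge\Theta$ and contract.

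Now begin with $D\der D\wedge\Theta$ and run the given derivation on the left conjunct. Replace each forbidden step by
\[
\xi[A]\wedge\Theta\der\xi[\Theta]\wedge\Theta\der(\xi[\top]\wedge\Theta)\wedge\Theta\der\xi[\top]\wedge\Theta.
\]
We arrive at $F\wedge\Theta$. Distributivity, which is strict, gives $F\vee\bigvee_j(F\wedge L_j)$. By (\ref{push}), move each $L_j$ next to one of its occurrences in $F$, and apply $L_j\wedge L_j\to L_j$. Finally, contract the copies of $F$.
\end{proof}

\begin{lemma}\label{tocl8}
Let $C$ be a circuit and $F=F_C$. From a strict derivation $E_F\der F$ one can construct a \CL-proof of $C$, in either measure.
\end{lemma}

\begin{proof}
Consider circuits whose gates have at most two children. Such a circuit {\em displays} the formula obtained by undoing its sharing and omitting its unary gates, with the children of a gate taken in any order.

Given such a circuit, go through its gates, children first. Shorten the current gate if it has a single child. Otherwise merge it with an earlier gate of the same type and with the same children, if there is one. Neither size increases. Up to the names of nodes, the outcome depends only on the displayed formula, and it does not change if a subformula $G\circ G$ is replaced by $G$. Restructuring is reversible, so we can pass between any two circuits displaying the same formula. For the same reason, steps by commutativity, contraction, cocontraction and $A\wedge A\to A$ need no further work.

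For any other step $\xi[l]\to\xi[r]$, pass to a circuit that displays $\xi[l]$ as follows. The gates of $\xi$ form a separate part, and all its holes lead to one unary gate. The child of this gate is the root of a private copy of the left side of the rule, in which each schematic letter is entered through a unary gate of its own. The rule is now carried out on this copy.
\begin{itemize}
\item Associativity is a flattening followed by a deepening.
\item A unit is removed by flattening, and inserted by lengthening and deepening.
\item For $\bot\to A$, weakening gives the childless disjunctive gate a child that displays $A$, reusing the ports already present.
\item For switch, insert a disjunctive gate as the parent of the conjunction by lengthening, and apply pulldown.
\end{itemize}
In each case the result displays $\xi[r]$, and all sizes involved are polynomial in the size of the step.

A circuit displaying $E_F$ is proved by deepenings and one coupling for each conjunct. At the other end, $C$ can be restructured into a circuit displaying $F$, and hence conversely.
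\end{proof}

\begin{theorem}\label{cl8}
In either measure, from a \CLS-proof of any cirquent one can construct a \CL-proof of it. On circuits, \CL\ is p-equivalent to extended Frege with respect to ordinary (compressed) size, and to Frege with respect to unfolded size.
\end{theorem}

\begin{proof}
Lemmas \ref{positive}, \ref{strict} and \ref{tocl8} turn a Frege proof of a circuit into a \CL-proof, in either measure. Lemma \ref{tofrege} gives the converse. Given a \CLS-proof of an arbitrary cirquent $C$, the same lemmas give a \CL-proof of a circuit $C'$ that has $C$ as an instance. Renaming atoms throughout turns this into a proof of $C$.
\end{proof}

\section{\CL\ versus \KS}\label{s6}

Read a formula as an electrical network, with $\wedge$ as series connection and $\vee$ as parallel connection, so that low resistance plays the role of truth. Cocontraction doubles a resistance, and can do so again and again. We will see that without it, a short proof forces its conclusion to have low resistance. With numbers as resistances this says nothing, because every tautology then has low resistance. With matrices it gives a lower bound.

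\subsection{Resistances}

In this section a {\bf resistance} is a bounded, positive, invertible operator on a complex Hilbert space. We write $\Re T=(T+T^*)/2$. The {\bf parallel sum} of Anderson and Duffin \cite{AD69} is $a:b=(a^{-1}+b^{-1})^{-1}$. It is commutative, associative and monotone, and
\begin{equation}\label{var}
\langle\zeta,(a:b)\zeta\rangle=\min_{\alpha+\beta=\zeta}\bigl(\langle\alpha,a\alpha\rangle+\langle\beta,b\beta\rangle\bigr),
\end{equation}
the minimum being attained when $a\alpha=b\beta$. Using one splitting of $\zeta$ twice, we get their inequality
\begin{equation}\label{medial}
(a:c)+(b:d)\le(a+b):(c+d),
\end{equation}
which corresponds to medial. Switch needs a hypothesis.

\begin{definition}
A set $\cal P$ of resistances is {\bf compatible} if $\Re(ab^{-1}c)\ge0$ for all $a,b,c\in\cal P$.
\end{definition}

\begin{lemma}\label{compat}
Let $\cal P$ be compatible. Then so is $Z^*{\cal P}Z$ for invertible $Z$, and so is the closure of $\cal P$ under positive multiples, sums and parallel sums. All $a,b,c$ in this closure satisfy
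\begin{equation}\label{switch}
(a+b):c\le a+(b:c).
\end{equation}
\end{lemma}

\begin{proof}
The claims about $Z$ and about multiples are immediate. The operator $ab^{-1}c$ is additive in each of $a$, $b^{-1}$ and $c$. For invertible $T$, we have $\Re T\ge0$ iff $\Re T^{-1}\ge0$. So the condition on a triple is equivalent to $\Re(c^{-1}ba^{-1})\ge0$, and this operator is additive in each of $a^{-1}$, $b$ and $c^{-1}$. Thus, in each of its three arguments separately, the condition is preserved by both sums and parallel sums. Induction shows that the closure is compatible.

Let $\zeta=\alpha+\beta$ be the optimal splitting for $b:c$, so that $\beta=c^{-1}b\alpha$. Then
\[
\langle\zeta,a\zeta\rangle=\langle\alpha,a\alpha\rangle+2\Re\langle\alpha,ac^{-1}b\alpha\rangle+\langle\beta,a\beta\rangle\ge\langle\alpha,a\alpha\rangle.
\]
Using the same splitting in (\ref{var}) for $(a+b):c$ gives (\ref{switch}).
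\end{proof}

We adjoin a least value $0$ and a greatest value $\infty$, with $0+a=a$, $\infty+a=\infty$, $0:a=0$ and $\infty:a=a$. By inspection, (\ref{medial}) and (\ref{switch}) remain true. Given a resistance $r_x$ for each literal $x$, define the {\bf value} $R(F)$ of a formula by reading $\wedge,\vee,\top,\bot$ as $+,\,:\,,0,\infty$.

\begin{lemma}\label{sound}
Suppose that the $r_x$ form a compatible set and that $r_x:r_{\neg x}\le\gamma$ for all $x$, where $\gamma$ is a number. If $F$ has a \KS-proof with at most $N$ identity steps, $N\ge1$, then $R(F)\le\gamma N^2$.
\end{lemma}

\begin{proof}
Give a weight to each occurrence of a literal in the proof. The two occurrences created by an identity get weight $1$, and one created by a weakening gets weight $0$. Contraction adds weights. All other rules and equations only move occurrences, which keep their weights. No weight exceeds $N$. Evaluate an occurrence of $x$ of weight $k$ as $r_x/k$, meaning $\infty$ if $k=0$.

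The equations and weakening preserve the value of a line. So does contraction, since $(r/k):(r/k')=r/(k+k')$. By (\ref{medial}) and (\ref{switch}), medial and switch do not increase it. Induction on a one-hole context $\xi$, using (\ref{switch}) at disjunctions, shows that the value of $\xi[G]$ is at most that of $\xi[\top]$ plus that of $G$. So an identity step adds at most $\gamma$.

The last line therefore has value at most $\gamma N$. By monotonicity and homogeneity, this value is at least $R(F)/N$.
\end{proof}

\subsection{The tautologies}

We hide Tseitin's parity contradiction in a system of approximate equations between angles. The parity bits will appear only after the angles have been lifted to real numbers, and there is no continuous way to do that. We make no attempt to optimize constants.

Consider the grid graph on $\{1,\dots,n\}^3$, with vertices $v$, edges $e$ and unit squares $f$. An edge lies in at most $4$ squares. A vertex lies in at most $6$ edges and $12$ squares, and each square at $v$ has exactly two edges at $v$. Fix a vertex $v_0$. Put $c_{v_0}=1$, and $c_v=0$ for all other $v$.

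An {\bf index} $i$ is an edge or a square. For angles $\varphi_i\in\mathbb R/\mathbb Z$, consider the following {\bf equations}, one for each edge and one for each vertex:
\begin{equation}\label{eqs}
2\varphi_e-\sum_{f\ni e}\varphi_f=0,\qquad\qquad\sum_{e\ni v}\varphi_e-\sum_{f\ni v}\varphi_f=\frac{c_v}2 .
\end{equation}
In each equation the absolute values of the coefficients add up to at most $18$.

Let $q=300$, and take atoms $P_{i,t}$ for $0\le t<q$. Call a tuple $(t_i)$, indexed by the indices of one equation, {\bf bad} if the two sides of that equation are at distance more than $36/q$ in $\mathbb R/\mathbb Z$ when $\varphi_i=t_i/q$. Define
\[
H_n\ =\ \bigvee_i\ \bigwedge_t\neg P_{i,t}\ \ \vee\ \bigvee_{(t_i)\ \mathrm{bad}}\ \bigwedge_iP_{i,t_i}.
\]
This is a disjunction of $O(n^3)$ terms of bounded length.

\begin{lemma}\label{easy}
$H_n$ has Frege proofs of polynomial size.
\end{lemma}

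\begin{proof}
Suppose that $H_n$ is false. Let $t_i$ be the least $t$ with $P_{i,t}$ true. No tuple of these numbers is bad, so there are unique integers $z_e,m_v$ with
\[
2t_e-\sum_{f\ni e}t_f=qz_e+\alpha_e,\qquad\sum_{e\ni v}t_e-\sum_{f\ni v}t_f=qm_v+\frac{qc_v}2+\alpha_v,\qquad|\alpha_e|,|\alpha_v|\le36.
\]
The sum over $e\ni v$ of the first left side is twice the second left side. Hence
\[
q\,\Bigl|\sum_{e\ni v}z_e-2m_v-c_v\Bigr|\le8\cdot36<q,
\]
and so $\sum_{e\ni v}z_e\equiv c_v\pmod2$. The parity of $z_e$ depends on boundedly many atoms, so each of these congruences has a short Frege proof from $\neg H_n$. Adding them over all $v$ gives $0\equiv1$. This last step is the refutation of Tseitin's formulas, which has polynomial size in Frege \cite{Urq87}.
\end{proof}

\subsection{Solving the equations locally}

Assume from now on that $n$ is large. We treat sets of edges as vectors over $\mathbb F_2$. For a set $O$ of edges, let $dO$ be the set of squares that contain an odd number of edges of $O$. A {\bf coboundary} is the set $\delta S$ of edges leaving a set $S$ of vertices. Clearly $d\delta S=0$.

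Call $\delta S$ {\bf small} if $|\delta S|\le n^2/8$. In that case let $\sgn(\delta S)$ be $-1$ if $v_0$ lies in the smaller of $S$ and its complement, and $1$ otherwise. The use of such locally consistent signs goes back to Grigoriev \cite{Gri01}.

\begin{lemma}\label{grid}
(a) If $|dO|<n$, then there is $O'$ such that $O+O'$ is a coboundary and $|O'|\le n|dO|$. In particular, if $dO=0$, then $O$ is a coboundary.

(b) If $X$, $Y$ and $X+Y$ are small coboundaries, then $\sgn(X+Y)=\sgn X\cdot\sgn Y$.
\end{lemma}

\begin{proof}
(a) Some horizontal layer contains no square of $dO$. The cycles of this layer are generated by its squares, so $O$ is a coboundary within it. By adding a coboundary of the whole grid, we get a set $O'$ that contains no edge of this layer and no vertical edge. A horizontal edge is then in $O'$ only if the vertical strip of squares joining it to the layer meets $dO$. A square lies in the strips of at most $n$ edges.

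(b) Join each ordered pair of vertices by the path that corrects the three coordinates in order. An edge lies on at most $n^4$ of these paths, so $|S|(n^3-|S|)\le n^4|\delta S|$. Hence the smaller side of a small coboundary has at most $n^3/4$ vertices. The symmetric difference of the smaller sides of $X$ and $Y$ is a side of $X+Y$ with at most $n^3/2$ vertices, so it is the smaller side.
\end{proof}

Define integer vectors, with one coordinate for each square, by
\[
u_f=2\cdot{\bf 1}_f,\qquad u_e=\sum_{f\ni e}{\bf 1}_f .
\]
They are nonzero, satisfy $\|u_i\|_1\le4$, and solve (\ref{eqs}) with all right sides replaced by $0$. Let $\Lambda$ be the lattice they generate, and let $U_i$ be the unitary shift by $u_i$ on $\ell^2(\Lambda)$. Put $X_e=\{e\}$ and $X_f=\emptyset$, so that $u_i\equiv dX_i\pmod 2$. Let
\[
\rho=n/20,\qquad\Omega=\{\kappa\in\Lambda:\|\kappa\|_1\le\rho\},
\]
and let $\Pi$ be the projection onto the finite-dimensional space $\ell^2(\Omega)$. By Lemma \ref{grid}(a), for each $\kappa\in\Omega$ we can choose $O_\kappa$ with $dO_\kappa\equiv\kappa\pmod2$ and $|O_\kappa|\le n\rho$. Every coboundary used below has at most $2n\rho+6$ edges, and so is small.

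Put $\lambda=(\rho/1152)^{1/3}$. To the literals $P_{i,t}$ and $\neg P_{i,t}$, both said to have index $i$, we attach the functions
\[
g_{P_{i,t}}(\varphi)=\exp\Bigl(\lambda\bigl(\cos\tfrac{2\pi}q-\cos2\pi(\varphi-\tfrac tq)\bigr)\Bigr),\qquad g_{\neg P_{i,t}}=1/g_{P_{i,t}} .
\]
Their values lie between $e^{-2\lambda}$ and $e^{2\lambda}$. If $\hat g(j)$ are the Fourier coefficients of such a function and $V$ is unitary, we write $g(V)=\sum_j\hat g(j)V^j$.

For a literal $x$ of index $i$, define a Hermitian matrix $G_x$ on $\ell^2(\Omega)$ by
\[
G_x(\kappa,\kappa')=\hat g_x(j)\cdot\sgn(O_\kappa+O_{\kappa'}+jX_i)\quad\mbox{if }\kappa-\kappa'=ju_i\mbox{ with }j\in\mathbb Z,
\]
with all other entries zero. The argument of $\sgn$ is killed by $d$, so it is a coboundary.

\begin{lemma}\label{gauge}
Let $J$ be a set of indices that contains at most six edges. There are signs $s_i$ for $i\in J$, and a diagonal matrix $\Gamma$ with entries $\pm1$, such that with $V_i=s_iU_i$ we have
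\[
\Gamma G_x\Gamma=\Pi\,g_x(V_i)\,\Pi\quad\mbox{on }\ell^2(\Omega)
\]
for every literal $x$ of index $i\in J$. Moreover, every point $(e^{2\pi\sqrt{-1}\varphi_i})_{i\in J}$ of the joint spectrum of the $V_i$ solves all the equations whose indices lie in $J$.
\end{lemma}

\begin{proof}
On the coboundaries contained in $J$, the function $\sgn$ is a character. Extend it to a character $s$ on all sets of edges of $J$, and put $s_i=s(X_i)$.

In each coset of the group generated by $\{u_i:i\in J\}$ that meets $\Omega$, fix a point $\kappa_0\in\Omega$. For $\kappa\in\Omega$ in this coset, choose a set $X$ of edges of $J$ with $dX\equiv\kappa-\kappa_0\pmod2$, and put
\[
\Gamma(\kappa)=s(X)\cdot\sgn(O_\kappa+O_{\kappa_0}+X).
\]
Two choices of $X$ differ by a coboundary inside $J$, on which $s$ and $\sgn$ agree. So by Lemma \ref{grid}(b) the choice does not matter. If $\kappa-\kappa'=ju_i$, we may choose sets for $\kappa$ and $\kappa'$ that differ by $jX_i$, and then
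\[
\Gamma(\kappa)\Gamma(\kappa')=s_i^j\cdot\sgn(O_\kappa+O_{\kappa'}+jX_i).
\]
So the corresponding entry of $\Gamma G_x\Gamma$ is $\hat g_x(j)s_i^j$, as required.

The $U_i$ commute and satisfy the multiplicative form of the homogeneous equations. Also $s_f=1$ and $s_e^2=1$. If all edges at $v$ are in $J$, then $\prod_{e\ni v}s_e=\sgn(\delta\{v\})=(-1)^{c_v}$. So the $V_i$ satisfy the multiplicative form of (\ref{eqs}).
\end{proof}

\subsection{The lower bound}

The matrices $G_x$ behave like commuting operators except near the boundary of $\Omega$. We suppress that boundary with a slowly varying weight. Put
\[
\varepsilon=\frac1{4\lambda},\qquad w(\kappa)=\prod_f\cosh(\varepsilon\kappa_f),\qquad\eta=e^{-18\lambda},
\]
and let $M$ be the diagonal operator on $\ell^2(\Lambda)$ with entries $1/w(\kappa)+\eta$. Then $\eta\le M\le2$ and $M(0)\ge1$. Since $\kappa$ is integral, $w(\kappa)\ge(\cosh\varepsilon)^{\|\kappa\|_1}\ge\exp(\varepsilon^2\|\kappa\|_1/4)$. As $\varepsilon^2\rho/4=18\lambda$, we get
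\begin{equation}\label{outside}
M(\kappa)\le2\eta\quad\mbox{for }\kappa\notin\Omega.
\end{equation}

\begin{lemma}\label{weight}
Let $J$ and $V_i$ be as in Lemma \ref{gauge}. The operator $M^{-1}$ and the operators $g_x(V_i)$, for literals $x$ of index $i\in J$, form a compatible set.
\end{lemma}

\begin{proof}
Let $g,g'$ be two of the commuting operators $g_x(V_i)$, and let $h=g'g^{-1}$. We first show that $\Re(Mh)\ge0$. Since $h$ is positive, it is enough to show that $\Re\langle\zeta,w^{-1}h\zeta\rangle\ge0$ for finitely supported $\zeta$. With $\alpha=w^{-1}\zeta$, this is $\Re\langle\alpha,hw\alpha\rangle$.

The function $w$ is the average of the functions $w_\sigma(\kappa)=\exp(\varepsilon\sum_f\sigma_f\kappa_f)$ over all sign vectors $\sigma$. For each of them,
\[
\langle\alpha,hw_\sigma\alpha\rangle=\langle w_\sigma^{1/2}\alpha,\,h_\sigma w_\sigma^{1/2}\alpha\rangle,
\]
where $h_\sigma$ has the matrix $w_\sigma^{-1/2}hw_\sigma^{1/2}$. This conjugation multiplies $V_i$ by $e^{-y_i}$, for a real $y_i$ with $|y_i|\le2\varepsilon$.

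Now $h$ is the exponential of a real constant plus two terms of the form $\pm\frac\lambda2(\omega V_i+\bar\omega V_i^{-1})$, with $|\omega|=1$. Expanding the exponential, we see that $h_\sigma$ is the same expression with $e^{-y_i}V_i$ in place of $V_i$. So $h_\sigma$ is the exponential of a normal operator whose imaginary part has norm at most $2\lambda\sinh(2\varepsilon)<\pi/2$. Therefore $\Re h_\sigma\ge0$, and $\Re(Mh)\ge0$ follows.

It remains to check the triples. If $M^{-1}$ occurs in a triple zero, two or three times, the product is a positive operator. The product $gMg'$ equals $g(Mh)g$. The product $M^{-1}g'^{-1}g$ is the inverse of $hM=(Mh)^*$. The remaining case is the adjoint of this one.
\end{proof}

We can now define our resistances. They are the following matrices on $\ell^2(\Omega)$:
\[
r_x=1+M^{1/2}G_xM^{1/2}.
\]

\begin{lemma}\label{model}
The $r_x$ form a compatible set of resistances, and $r_x:r_{\neg x}\le6$. There is an absolute constant $\mu>0$ such that every term of $H_n$ has value at least $e^{\mu\lambda}M$ on $\ell^2(\Omega)$.
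\end{lemma}

\begin{proof}
Fix literals $x,y,z$, and apply Lemma \ref{gauge} to the set of their indices. For any literal $x$ with index $i$ in this set, consider the operators
\[
b_x=M^{1/2}g_x(V_i)M^{1/2},\qquad a_x=1+b_x
\]
on $\ell^2(\Lambda)$. By Lemmas \ref{weight} and \ref{compat}, the operators $1$, $b_x$ and $a_x$ all lie in one compatible set. With $Q=3e^{2\lambda}$ we have $1\le a_x\le Q$. Expand $(1+b_x)a_y^{-1}(1+b_z)$ into four terms. All have nonnegative real part, and one is $a_y^{-1}$. So
\begin{equation}\label{margin}
\Re(a_xa_y^{-1}a_z)\ge1/Q .
\end{equation}

Let $a_x'=\Pi a_x\Pi+(1-\Pi)a_x(1-\Pi)$. Then $1\le a'_x\le Q$. As $\Gamma$ commutes with $M$, the block of $a'_x$ on $\ell^2(\Omega)$ is $\Gamma r_x\Gamma$. In particular, $r_x$ is a resistance. By (\ref{outside}),
\[
\|a'_x-a_x\|=\|\Pi b_x(1-\Pi)\|\le\sqrt2\cdot e^{2\lambda}\cdot\sqrt{2\eta}\le Qe^{-9\lambda}.
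\]
Replacing the three factors in (\ref{margin}) by their primed versions, one at a time, changes the product by at most $3Q^2\cdot Qe^{-9\lambda}$ in norm. This is at most $1/Q$ once $\lambda\ge6$. So the primed product has nonnegative real part. Its block on $\ell^2(\Omega)$ is $\Gamma r_xr_y^{-1}r_z\Gamma$, which proves compatibility.

Next, $b_x:b_{\neg x}\le M/2\le1$, because $g:g^{-1}\le1/2$. Two applications of (\ref{switch}) give $a_x:a_{\neg x}\le2+(b_x:b_{\neg x})\le3$. Since $a'_x\le2a_x$ and $a'_{\neg x}\le2a_{\neg x}$, we get $a'_x:a'_{\neg x}\le6$, and hence $r_x:r_{\neg x}\le6$.

Finally, let
\[
\mu=\min\bigl\{\cos\tfrac\pi q-\cos\tfrac{2\pi}q,\ \cos\tfrac{2\pi}q-\cos\tfrac{4\pi}q\bigr\}.
\]
Take a term of $H_n$, apply Lemma \ref{gauge} to its indices, and consider a point $(\varphi_i)$ of the joint spectrum. If the term is $\bigwedge_t\neg P_{i,t}$, then $\varphi_i$ is within $1/(2q)$ of some $t/q$. If it comes from a bad tuple $(t_i)$, then $(\varphi_i)$ solves the equation exactly, so some $\varphi_i$ is at distance more than $2/q$ from $t_i/q$. In both cases some literal $x$ of the term has $g_x(\varphi_i)\ge e^{\mu\lambda}$.

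Summing over the literals of the term, we get $\sum_xg_x(V_i)\ge e^{\mu\lambda}$. Compressing by $\Pi$ gives $\sum_xG_x\ge e^{\mu\lambda}$, and so $\sum_xr_x\ge e^{\mu\lambda}M$.
\end{proof}

\begin{theorem}\label{lower}
The tautologies $H_n$ have polynomial size proofs in Frege, in $\KSc$ and, as circuits, in \CL. Every \KS-proof of $H_n$ contains $2^{\Omega(n^{1/3})}$ identity steps.
\end{theorem}

\begin{proof}
The upper bounds follow from Lemma \ref{easy} and Theorems \ref{ksc} and \ref{cl8}.

Let $\tau=O(n^3)$ be the number of terms of $H_n$. By Lemma \ref{model}, $R(H_n)\ge e^{\mu\lambda}M/\tau$. If a \KS-proof has at most $N$ identity steps, then $R(H_n)\le6N^2$ by Lemma \ref{sound}. Comparing the diagonal entries at $\kappa=0$ gives $6N^2\ge e^{\mu\lambda}/\tau$, where $\lambda$ is a constant multiple of $n^{1/3}$.
\end{proof}

\end{document}
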